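# Activation energies of heat and momentum transport in the rotor chain with conservative noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** The chain of coupled rotors is believed to conduct heat normally because phase slips destroy the conservation of stretch. We determine the resulting transport laws at low temperature $T$, for a chain perturbed by an exchange noise that conserves stretch, momentum and energy. Every slip is then caused by the Hamiltonian motion. For a potential barrier $\Delta$, we prove that the lifetime of the stretch and the momentum diffusivity grow as $e^{\Delta/T}$, while the thermal conductivity grows as $e^{\Delta/2T}$. Both activation energies are exact. The bounds are uniform in frequency and describe the whole crossover from anomalous to normal transport.

---

In most momentum-conserving chains the heat conductivity $\kappa$ diverges with the system size [1]. The rotor chain is the standard exception [2]. Das and Dhar [3] and Spohn [4] explained this by fluctuating hydrodynamics: the stretch of a bond is an angle, phase slips destroy its conservation, and the Euler currents vanish. At low temperature slips are rare. From simulations and a one-particle Kramers picture, Ref. [3] proposed that the stretch survives for a time $e^{\Delta/T}$ and that transport is anomalous until then. The idea that slips cut off the anomalous growth also appears in [1], which reports a fit $\kappa\approx e^{1.2/T}$ for $\Delta=2$. The form of the crossover was left open in [4].

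Rigorous work on these questions has relied on adding noise. The rotor has finite transport coefficients if the signs of the stretches are flipped at random [5,6], but that noise destroys the stretch by itself. With a noise that respects the conservation laws, the harmonic chain has conductivity of order $\lambda^{-1/2}$ at frequency $\lambda$, and this is an upper bound for anharmonic chains [7]. A lower bound $\lambda^{-1/4}$ is known for exponential interactions [8]. When a conservation law of a harmonic chain is broken by hand at a small rate, the conductivity scales as the inverse square root of that rate [9]. The aim of this paper is to obtain the exact exponents for the nonlinear rotor, where the breaking must come from the dynamics.

We consider a ring of $N$ sites with stretches $r_x\in\mathbb R/2\pi\mathbb Z$, momenta $p_x$ and energies $e_x=p_x^2/2+V(r_x)$. The potential is smooth, even, and non-decreasing on $[0,\pi]$, with $V(0)=0$ and $V(\pi)=\Delta>0$. The model of [3] is $V=V_0(1-\cos r)$, with $\Delta=2V_0$. Writing $V_x'=V'(r_x)$, the generator is $L=A+\gamma S$, where

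$$
A=\sum_x A_x,\qquad A_x=(p_{x+1}-p_x)\partial_{r_x}+V_x'(\partial_{p_x}-\partial_{p_{x+1}}),\qquad S=\sum_\sigma(\sigma-1).\tag{1}
$$

Here $\sigma$ runs over the swaps $p_x\leftrightarrow p_{x+1}$ and $r_x\leftrightarrow r_{x+1}$. A swap only permutes variables, so it never causes a slip.

Angular brackets denote the product Gibbs measure at $T=1/\beta$. The density of one stretch is $\rho=e^{-\beta V}/Z_-$, where $Z_\pm=\int_{-\pi}^{\pi} e^{\pm\beta V}dr$. For a local function $f$, let $\hat f$ be the sum of its translates. For a centred $J$, put $K_J=N^{-1}\langle \hat J(\lambda-L)^{-1}\hat J\rangle$, with $N\to\infty$ taken first. All bounds below hold for every limit point. With the energy current $j=-p_1V_0'$ and $r_0\in(-\pi,\pi]$, the Green–Kubo formulas are

$$
D(\lambda)=\gamma+\beta K_{V_0'},\qquad \kappa(\lambda)=\gamma\beta^2\,\mathrm{Var}(e_0)+\beta^2K_j,\qquad \tau(\lambda)=K_{r_0}/\langle r_0^2\rangle .\tag{2}
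$$

The first two measure the spreading of momentum and energy on the time scale $1/\lambda$. The third is the Laplace transform of the normalized stretch correlation studied in [3].

We write $a\lesssim b$ if $a\le C(T+T^{-1}+\gamma+\gamma^{-1})^Cb$, where $C$ depends only on $V$ and on the number $\delta$ below. A quantity that is $\lesssim1$ may thus be polynomially large in $\beta$. The symbol $\asymp$ means both $\lesssim$ and $\gtrsim$.

**Theorem.** *Let $T,\gamma,\delta>0$ and $0<\lambda\le1$, and set $\mu=\lambda+e^{-\Delta/T}$. Then*

$$
D(\lambda)\asymp\tau(\lambda)\asymp\mu^{-1},\qquad \mu^{-1/2+\delta}\lesssim\kappa(\lambda)\lesssim\mu^{-1/2}.\tag{3}
$$

*In particular, let $D,\tau,\kappa$ be any limit points as $\lambda\to0$. If $\gamma$ is fixed, or more generally if $T\log\gamma\to0$, then*

$$
\lim_{T\to0}T\log D=\lim_{T\to0}T\log\tau=\Delta,\qquad \lim_{T\to0}T\log\kappa=\frac\Delta2 .\tag{4}
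$$

*Except for the lower bound on $\kappa$, these statements also hold when only momenta are swapped.*

In that last case $\mathrm{Var}(e_0)$ in (2) is replaced by $T^2/2$. We prove the upper bounds first, then the Kramers lower bound, and finally the lower bound on $\kappa$. Note that $\log(2+1/\mu)\lesssim1$.

Our starting point is a dual form of the resolvent method [6,10]. Let $(f,g)=N^{-1}\mathrm{Cov}(\hat f,\hat g)$ and $\|f\|^2=(f,f)$, and let $\|f\|_2$ be the ordinary $L^2$ norm. Fix $J\in\{V_0',r_0,j\}$ and define

$$
u=(\lambda-L)^{-1}\hat J,\qquad Q=(1+K_J)^{1/2},\qquad \ell(f)=\lim_N\frac{\langle u\hat f\rangle}{NQ},
$$

using a Banach limit along a sequence on which $K_J$ converges. The functional $\ell$ is translation invariant, and $\ell(J)=K_J/Q$. Since $A$ is antisymmetric, $\langle u(\lambda-\gamma S)u\rangle=NK_J$. The Cauchy–Schwarz inequality and the resolvent equation give

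$$
|\ell(f)|\le\lambda^{-1/2}\|f\|,\tag{5a}
$$
$$
|\ell((\sigma-1)f)|\le(2/\gamma)^{1/2}\|f\|_2,\tag{5b}
$$
$$
|\ell(Af)-(J,f)/Q|\le\big(f,(\lambda-\gamma S)f\big)^{1/2}.\tag{5c}
$$

Each right side may be multiplied by $K_J^{1/2}/Q\le1$.

A *letter* is a centred function of one variable. It is either a Hermite polynomial $H_m(p_x)$, with $H_1=p$ and $H_{m+1}=pH_m-TH_m'$, or a smooth function of $r_x$ whose derivatives of every order are $\lesssim1$. A *word* is a product of letters in distinct variables. In any one statement, words have bounded length and use a fixed finite list of functions.

Words on different sets of variables are orthogonal, so $\Psi=\sum_w c_ww$ satisfies $\|\Psi\|_2\lesssim|c|$, the Euclidean norm of the coefficients. Moreover, $A\Psi$ is a combination of words with coefficient norm $\lesssim|c|$. Indeed, $A_xw$ has zero mean over $(r_x,p_x,p_{x+1})$, so each word of $A\Psi$ comes from boundedly many pairs $(x,w)$.

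Conjugating $A$ by swaps produces local motions, an idea that goes back to [11]. Call $d$ *admissible* if $\sum d_x=\sum xd_x=0$. For admissible $d$ and a vector $a$ with $\sum a_x=0$, put

$$
\mathcal X_{a,d}=(a\cdot p)\,d\cdot\nabla_r-(d\cdot V')\,a\cdot\nabla_p .\tag{6}
$$

**Lemma 1.** *Let $a$ and $d$ be supported in an interval $I$ of $R$ sites. Let $\Phi$ be a $C^1$ function of the variables in $I$, and put $[\Phi]=\|(1+|p_I|)(|\Phi|+|\nabla\Phi|)\|_2$. Summing over words outside $I$, including the empty word,*

$$
\Big(\sum_w|\ell(w\,\mathcal X_{a,d}\Phi)|^2\Big)^{1/2}\lesssim R^C|a|\,|d|\,[\Phi].
$$

*Proof.* Let $\sigma_x$ swap $p_x$ and $p_{x+1}$. Direct calculation gives $A-\sigma_xA\sigma_x=\mathcal X_{a,d}$ with $a=\delta_x-\delta_{x+1}$ and $d=\delta_{x-1}-2\delta_x+\delta_{x+1}$. Conjugation by a permutation of the momenta turns $a$ into any $\delta_y-\delta_{y+1}$. Such vectors span all the required $a$ and $d$, with coefficients polynomial in $R$. It therefore suffices to treat $\mathcal X=\Pi A\Pi^{-1}-\Pi'A\Pi'^{-1}$, where $\Pi,\Pi'$ permute the momenta in $I$.

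Take $\Psi=\sum c_ww$ with $|c|=1$. Then

$$
\Psi\mathcal X\Phi=(\Pi-1)A\Pi^{-1}(\Phi\Psi)-(\Pi'-1)A\Pi'^{-1}(\Phi\Psi)+Ag,\qquad g=\Psi\,(\Pi^{-1}-\Pi'^{-1})\Phi .
$$

Each permutation is a product of at most $R^2$ swaps, and $\|A\Pi^{-1}(\Phi\Psi)\|_2\lesssim R[\Phi]$. So (5b) bounds the first two terms.

Expand $g$ into orthogonal components according to the set of variables on which they depend. Each set has at least one variable in $I$ and boundedly many outside. It thus has $O(R)$ elements, and only $O(R)$ of its translates can occur. Hence $\|g\|^2+(g,-Sg)\lesssim R^2[\Phi]^2$, and (5c) bounds the last term. ∎

The next lemma uses the periodicity of the potential. We drag one bond around the circle, while a nearby block absorbs the stretch and lends the energy. Only one bond crosses the barrier at a time, which gives the sharp exponent.

**Lemma 2.** *If $\phi$ is odd and $|\phi|\lesssim1$, then $\sum_w|\ell(w\,\phi(r_0))|^2\lesssim\mu^{-1}$, where $w$ runs over words not involving $r_0$.*

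*Proof.* By (5a) the sum is $\lesssim\lambda^{-1}$, so we need the bound $e^{\beta\Delta}$. By approximation in $L^2$ we may take $\phi$ continuous.

Take a block of $2\nu+1$ sites to the right of site $0$. Label its first $M$ bonds $1,\dots,M$, and let $\varrho=\prod_{y=1}^M\rho(r_y)$. For $i=1,2$, let $v_i$ be the orthogonal projection of $\delta_i$ onto the affine sequences in $\mathbb R^M$. Then $v_i-\delta_i$ is admissible and $|v_i|^2\le4/M$. Define

$$
m[v,v'](r)=\int_0^1\!\!\int_0^1\varrho(r+2\pi sv+2\pi s'v')\,ds\,ds',
$$

and set $m_0=m[v_1,v_2]$, $m_1=m[v_1-\delta_1,v_2]$, $m_2=m[v_1,v_2-\delta_2]$. Because $\varrho$ is periodic,

$$
v_i\cdot\nabla m_0=(v_i-\delta_i)\cdot\nabla m_i .\tag{7}
$$

The integral $\int\rho(r+s)^2\rho(r)^{-1}dr$ is at most $e^{\beta\|V''\|_\infty s^2}$, and also at most $e^{\beta\Delta}$. Taking $M$ to be a large multiple of $1+\beta$, we get

$$
\|m_0/\varrho\|_2^2\le1.1,\qquad \|m_i/\varrho\|_2^2\le1.1\,e^{\beta\Delta},\qquad |\nabla m_i|\lesssim m_i\qquad(i=0,1,2).\tag{8}
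$$

Let $\mathcal E$ be the kinetic energy of the block in its centre-of-mass frame. Its density is $\eta(\mathcal E)\propto\mathcal E^{\nu-1}e^{-\beta\mathcal E}$. For $1\le z\le z_*=(M+1)\Delta+1$, put

$$
b_z=\eta(\mathcal E-z)/\eta(\mathcal E)=(1-z/\mathcal E)_+^{\nu-1}e^{\beta z}.
$$

The inequalities $1-s\le e^{-s}$ and $1-1/s\le s-1$ give

$$
(1-z/\mathcal E)_+^{\nu-2}e^{\beta z}\le\bar b:=\exp\big(\beta z_*\,|\beta\mathcal E/(\nu-2)-1|\big).
$$

Thus $b_z\le\bar b$, and its first derivatives are $\lesssim\bar b$. Choose $\nu$ to be a large multiple of $M+(\beta z_*)^2$. The Gamma moment generating function then gives $\langle\bar b^4\rangle\le1.1$. Now set

$$
z=M\Delta+1-\sum_{y=1}^MV(r_y),\qquad \chi=(m_0/\varrho)\,b_z .
$$

Then $\langle\chi\rangle=1$, $\|1-\chi\|_2\le1/2$ and $[\chi]\lesssim1$.

We next write $\phi(r_0)\chi$ in the form required by Lemma 1. Let $E=\mathcal E-z+V(r_0)$, and let $\nabla_d$ be the derivative in $r$ along $d$ at fixed $E$. Let $\varpi=\rho(r_0)\varrho\,\eta(\mathcal E)$, and let $a_1,\dots,a_{2\nu}$ be an orthonormal basis of the zero-sum vectors on the block. For admissible $d$ supported on bond $0$ and the $M$ labelled bonds, and any $G(r_0,r,\mathcal E)$, differentiation gives

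$$
\frac{\nabla_dG}{\varpi}=\sum_i\mathcal X_{a_i,d}\Big[\frac{(a_i\cdot p)\,G}{2\mathcal E\varpi}\Big].\tag{9}
$$

Define $F(r_0,E)=\int_{-\pi}^{r_0}\phi(s)\rho(s)\eta(E-V(s))\,ds$. It is even and periodic in $r_0$, and

$$
\frac{F}{\rho(r_0)\eta(\mathcal E)}=\int_{-\pi}^{-|r_0|}\phi(s)\frac{\rho(s)}{\rho(r_0)}\,b_{z+V(s)-V(r_0)}\,ds .
$$

In this integral $V(s)\ge V(r_0)$. The ratio and its first derivatives are therefore $\lesssim\bar b$, and they vanish for $\mathcal E<1$.

Choose $\alpha_1,\alpha_2$ so that $d=\delta_{\text{bond }0}-\alpha_1v_1-\alpha_2v_2$ is admissible. They are at most linear in the distance to the block. By (7),

$$
\phi(r_0)\chi\,\varpi=m_0\,\partial_{r_0}F=\nabla_d(Fm_0)+\sum_{i=1,2}\alpha_i\nabla_{v_i-\delta_i}(Fm_i).
$$

By (8) and (9), $\phi(r_0)\chi$ is a sum of polynomially many terms $\mathcal X_{a,d}\Phi$ with $[\Phi]\lesssim e^{\beta\Delta/2}$.

Finally, cover the positive half-line with consecutive blocks. Given $w$, let $\chi_k$ be the copy of $\chi$ in block $k$, or $0$ if that block contains a letter of $w$. Only boundedly many blocks are skipped in this way. Insert

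$$
1=\sum_{k\le k_0}\chi_k\prod_{i<k}(1-\chi_i)+\prod_{i\le k_0}(1-\chi_i).
$$

The last term contributes nothing as $k_0\to\infty$, by (5a). In term $k$, let $I$ consist of site $0$ and the first $k$ blocks. Absorb into $\Phi$ the factors $1-\chi_i$ and the letters of $w$ inside $I$, since the vector fields of block $k$ commute with them. There are $\lesssim k^C$ arrangements of these letters, and $[\Phi]\lesssim k^C2^{-k}e^{\beta\Delta/2}$ for each. Lemma 1 and summation over $k$ finish the proof. ∎

The upper bounds follow. For $J=V_0'$ or $r_0$, Lemma 2 gives $K_J/Q\lesssim\mu^{-1/2}$, so $K_J\lesssim\mu^{-1}$. For $J=j$, let $g(y)=\ell(p_yV_0')$. Lemma 2 gives $\sum_y|g(y)|^2\lesssim\mu^{-1}$, and (5b) gives $\sum_y|g(y+1)-g(y)|^2\lesssim1$. Hence

$$
(K_j/Q)^2=|g(1)|^2\le2\|g\|_{\ell^2}\|\nabla g\|_{\ell^2}\lesssim\mu^{-1/2},
$$

and so $K_j\lesssim\mu^{-1/2}$.

To see that the stretch lives this long, we use the corrector for diffusion in a periodic potential [12]:

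$$
\theta(r)=r-\frac{2\pi}{Z_+}\int_0^re^{\beta V(s)}ds,\qquad \epsilon=\frac{4\pi^2}{Z_+Z_-}\lesssim e^{-\beta\Delta}.
$$

The function $\theta$ is an odd letter, and

$$
\langle|\theta'-1|\rangle=\langle(\theta'-1)^2\rangle=\epsilon,\qquad \langle V'\theta\rangle=T\langle\theta'\rangle=T(1-\epsilon).
$$

Since $1/\epsilon$ is the average of $\cosh\beta(V(r)-V(s))$ over the torus, $1-\epsilon\gtrsim1$. Also $\theta$ is nonnegative on $[0,\pi]$ with $\theta'(0)\ge1-\epsilon$. It follows that $\langle r\theta\rangle$, $\|\theta\|_2$ and $\langle r^2\rangle$ are all $\asymp1$.

The noise conserves $\hat\theta$, so $(J,\theta)/Q=\lambda\ell(\theta)+\ell(A\theta)$. Up to a telescoping term, $A\theta(r_0)=(\theta'(r_0)-\langle\theta'\rangle)(p_1-p_0)$, which is odd under $\sigma_0$. Then (5a) and (5b) give

$$
|(J,\theta)|\le K_J^{1/2}\Big(\sqrt\lambda\,\|\theta\|_2+\sqrt{T\epsilon(1-\epsilon)/\gamma}\Big).\tag{10}
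$$

This proves $D(\lambda),\tau(\lambda)\gtrsim\mu^{-1}$. As $\lambda\to0$ it gives $D\ge\gamma/\epsilon$, which for the cosine potential reads $D\ge\gamma I_0(V_0/T)^2$. So far we have not needed the swaps of stretches.

We turn to the lower bound on $\kappa$, and take $J=j$ from now on. Mode-coupling theory for even potentials [13] suggests that a sound wave of wave number $k$ is damped at rate $k^2+\mu$, so that $\kappa\sim\int dk/(k^2+\mu)$. A proof must control the scattering of sound by heat. We first show that $\ell$ is determined by local equilibrium, up to bounded errors.

Let $\xi^\theta,\xi^p,\xi^e$ be the normalized versions of $\theta(r)$, $p$ and $e-\langle e\rangle$. They are orthogonal by parity. Put

$$
W_\varphi=\prod_x\frac{e^{\varphi_x\cdot\xi_x}}{\langle e^{\varphi_x\cdot\xi_x}\rangle},\qquad \langle f\rangle_\varphi=\langle fW_\varphi\rangle .
$$

A *kernel* of degree $n$ is a translation-invariant function $F^{\alpha_1\dots\alpha_n}(x_1,\dots,x_n)$, with $\alpha_i\in\{\theta,p,e\}$. We call the pairs $(\alpha_i,x_i)$ its *legs*, and define

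$$
\mathcal W(F)=\frac1{n!}\sum F^{\alpha_1\dots\alpha_n}(x_1,\dots,x_n)\,\partial_{\varphi^{\alpha_1}_{x_1}}\cdots\partial_{\varphi^{\alpha_n}_{x_n}}W_\varphi\Big|_{\varphi=0}.
$$

This sum and the $\ell^2$ norm $\|F\|$ are taken modulo translations. In Fourier space a kernel depends on $\mathbf k\in(-\pi,\pi]^n$ with $\sum k_i=0$ modulo $2\pi$. Let $\omega=|\mathbf k|+\sqrt\mu$. Let $\omega_*=\omega$ on components with a $\theta$ leg, and $\omega_*=|\mathbf k|$ on the others.

The Taylor coefficients of $W_\varphi$ are products of centred one-site functions. Also, a swap leaves $W_\varphi$ unchanged when $\varphi$ agrees on its two sites. Therefore

$$
\|\mathcal W(F)\|\lesssim\|F\|,\qquad \|(\sigma-1)\hat{\mathcal W}(F)\|_2\lesssim\||\mathbf k|F\|.\tag{11}
$$

**Lemma 3.** *For each fixed $n$ there is a family $U=(U_1,\dots,U_{3n})$ of real symmetric $\ell^2$ kernels with $\|\omega_*U\|\lesssim1$ such that $\ell'=(\mathcal W(U),\cdot\,)$ satisfies*

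$$
\sum_w|\ell(w)-\ell'(w)|^2\lesssim1 .
$$

*The sum is over words of length at most $n$, modulo translations.*

*Proof.* Fix the letters of a word and regard $\ell(w)$ as a function of their positions. It lies in $\ell^2$ by (5a). Extend it to colliding positions by taking its value at a nearby placement on distinct sites. Nearby placements are connected by boundedly many swaps, so by (5b) the discrete gradient of the extension has norm $\lesssim1$.

Call $V'$, $H_1$ and $H_2$ the *slow* letters, and normalize them to be dual to $\xi^\theta,\xi^p,\xi^e$. On a slow word with $m$ distinct sites, $\ell'$ equals $U_m$ plus a combination of the $U_{m'}$, $m'>m$, evaluated at repeated positions. Equate this expression with the symmetrized extension of $\ell$, and solve successively for $U_{3n},\dots,U_1$. Then $\ell'=\ell$ on slow words with at most $3n$ letters on distinct sites.

Restriction to repeated positions is bounded on kernels and on their gradients, so $\||\mathbf k|U\|\lesssim1$. Since $\langle V'\rangle_\varphi$ is odd in $\varphi^\theta$, Lemma 2 and the same induction bound the components with a $\theta$ leg by $\mu^{-1/2}$. Thus $\|\omega_*U\|\lesssim1$.

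We claim that $\ell$ and $\ell'$ both have squared sum $\lesssim1$ on each of three families.

(a) *Differences $\sigma w-w$.* This follows from (5b). By (11), $\ell'$ also obeys (5b), up to a factor $\lesssim1$.

(b) *Words with four letters within bounded distance of one another.* Use (a) and the inequality $|f(y)|^2\le C\sum|\nabla f|^2$ for $f\in\ell^2(\mathbb Z^3)$, applied to the three relative positions. Transience is used in a similar way in [14].

(c) *Products $w\,\mathcal X\Phi$.* Here $\mathcal X=\mathcal X_{\delta_0-\delta_1,\,\delta_0-2\delta_1+\delta_2}$, $\Phi$ is a fixed word in $p_0,r_0$ or a Hermite letter in $p_0$, and $w$ avoids sites $0,1,2$. For $\ell$ this is Lemma 1. For $\ell'$, use $\langle\mathcal X\Phi\rangle_\varphi=-\langle\Phi\,\mathcal X\log W_\varphi\rangle_\varphi$. The field $\mathcal X$ conserves momentum and energy, and $\mathcal X\hat\theta=(p_0-p_1)\sum_x d_x(\theta'(r_x)-1)$. Each Taylor coefficient is therefore a combination of differences between neighbouring sites, plus terms $\lesssim\epsilon$ with a $\theta$ leg. The claim follows from $\|\omega_*U\|\lesssim1$.

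Given a letter $f(r)$, let $h=\beta\rho^{-1}\int_{-\pi}^rf\rho$, so that $Th'-V'h=f$. The function $h$ is periodic. Since $f$ is centred, we may integrate from the nearer of $\pm\pi$, and monotonicity of $V$ gives $|h|\lesssim1$. The equation then bounds its derivatives. Omitting words of length at least two,

$$
\begin{aligned}
\mathcal X\big(p_0h(r_0)\big)&=f(r_0)+\langle h'\rangle H_2(p_0)+\langle h\rangle(2V_1'-V_2')+\cdots,\\
\mathcal X\big(H_m(p_0)\theta(r_0)\big)&=(1-\epsilon)H_{m+1}(p_0)+\cdots\qquad(m\ge2).
\end{aligned}\tag{12}
$$

Now start from a word of length at most $n$. Move a letter that is not slow to a nearby empty interval, using (a). Then use (c) and (12) to replace it by slow letters and by groups of two or more letters. Repeat, stopping when one original letter has four descendants, in which case (b) applies.

The process ends after boundedly many steps, with coefficients $\lesssim1$. Each resulting word comes from boundedly many original words. The remaining words are slow and have length at most $3n$. After moving their letters to distinct sites, $\ell-\ell'$ vanishes on them. ∎

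Fix $n$ large, depending only on $\delta$. We now derive an equation for $U$. Introduce the sound modes $\xi^\pm=(\xi^\theta\pm\xi^p)/\sqrt2$, and call $\xi^e$ the heat mode. The sound speed is $c=(1-\epsilon)\sqrt T/\|\theta\|_2\asymp1$. The frequency of a configuration of legs is

$$
\Omega=c\sum_{+\text{ legs}}k_i-c\sum_{-\text{ legs}}k_i .
$$

We shall use operations in which one leg $k_1$ *splits* into two legs $k_1/2\pm y$, or two such legs *merge*. We write $\mathbf k,\Omega$ for the configuration with fewer legs and $\mathbf k',\Omega'$ for the other. Note that $|\mathbf k'|\asymp|\mathbf k|+|y|$. There are three types, with symbols $t$:

1. A sound leg and a sound–heat pair, with $|t|\lesssim|\mathbf k|$ and $|\partial\Omega'/\partial y|=c$.
2. A heat leg and any pair, with $|t|\lesssim|\Omega|$.
3. A heat leg and a pair $++$ or $--$. Here $t$ is $k_1$ times a constant of modulus $\asymp1$, and $\Omega'=\Omega\pm ck_1$.

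**Lemma 4.** *For kernels $F$ of degree $m$ with $2m+4\le n$,*

$$
\Big|\frac{i}{m!}\langle U,\Omega F\rangle+B(F)-\frac{\zeta}{Q}\int(F^{++}-F^{--})\,dk\Big|\lesssim\|\omega F\|.\tag{13}
$$

*Here $|\zeta|\asymp1$, and the integral is present only for $m=2$. The form $B(F)$ pairs $U$ with the splittings of $F$ of all three types and with its mergings of types 1 and 3.*

*Proof.* By density we may take $F$ finitely supported. Let $\mathcal J_x$ be the currents $(-p_{x+1},-V_x',-p_{x+1}V_x')$, normalized like $\xi$. Let $s_x=(\theta'(r_x)-1)(p_{x+1}-p_x)/\|\theta\|_2$. Then

$$
AW_\psi=\sum_x\big[(\psi_{x+1}-\psi_x)\cdot\mathcal J_x+\psi_x^\theta s_x\big]W_\psi .
$$

We may subtract from each bracket its mean under $\langle\cdot\rangle_\psi$, since these means sum to zero. The part $\psi^\theta_xs_x(1+\sigma_x)W_\psi/2$ is odd under $\sigma_x$, and $\|s_x\|_2\lesssim\sqrt\epsilon$. Every remaining term contains a difference $\psi_{x+1}-\psi_x$ and has zero mean over sites $x,x+1$. Modulo translations, therefore,

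$$
A\mathcal W(F)=(\sigma_0-1)f+\sum c_ww,\qquad \|f\|_2\lesssim\sqrt\epsilon\,\|F\|,\qquad |c|\lesssim\||\mathbf k|F\|.
$$

Combining this with (5b), (5c), (11) and Lemma 3 gives

$$
\big|(\mathcal W(U),A\mathcal W(F))-(j,\mathcal W(F))/Q\big|\lesssim\|\omega F\|.\tag{14}
$$

Call a term *negligible* if it is $\lesssim\|\omega F\|$.

The source term is generated by $-\sum_x\langle p_{x+1}\rangle_\psi\langle V_x'\rangle_\psi$. It vanishes in degree one. In degree two it gives the integral in (13) plus a negligible error. In higher degree it is $\lesssim\int|F|\le\|\omega F\|(\int\omega^{-2})^{1/2}$, which is negligible.

The first term of (14) is generated by

$$
\langle W_\varphi AW_\psi\rangle=\langle W_\varphi W_\psi\rangle\,v(\psi,\varphi),\qquad v(\psi,\varphi)=\sum_x\big\langle(\psi_{x+1}-\psi_x)\cdot\mathcal J_x+\psi_x^\theta s_x\big\rangle_{\psi+\varphi}.
$$

Antisymmetry of $A$ gives $v(\psi,\varphi)=-v(\varphi,\psi)$. The Taylor expansion is a finite sum over partitions of the legs of $F$ and $U$ into blocks. Each block contains legs of both kernels and conserves wave number. One block comes from $v$, and the others are one-site cumulants.

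The formula for $v$ bounds the symbol by $\omega$, evaluated on the legs of $F$. Antisymmetry bounds it by $\omega_*$, evaluated on the legs of $U$. Thus $|t|\lesssim\min(\omega,\omega_*)$.

Fix the total wave number of each block, and suppose that $g$ internal wave numbers remain. By Cauchy–Schwarz, the partition contributes at most

$$
\|\omega F\|\,\|\omega_*U\|\,\sup\Big(\int\frac{|t|^2}{\omega^2\omega_*^2}\,d^gy\Big)^{1/2}.
$$

For $g\ge2$ the integral is $\lesssim\int(\mu+|y|^2)^{-1}d^gy\lesssim1$, so the partition is negligible. Any part of a symbol that is $\lesssim\omega\omega_*$ is negligible too.

For $g\le1$ we may therefore linearize the symbols in the wave numbers. The error is at most the product of one wave number from each side. The terms containing $s_x$ in a three-leg block are $\lesssim\epsilon|\mathbf k'|$, and for a merging they have a $\theta$ leg in $U$, so they are also negligible. So are splittings and mergings that wrap around $2\pi$, since these have $|\mathbf k'|\gtrsim1$.

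The partitions with $g=0$ give the first term of (13). For $g=1$, a three-leg block from $v$ has symbol proportional to $k_1$. A three-leg cumulant is instead multiplied by the frequency of the other legs. The symmetry $(r,p)\to(-r,-p)$ forces an even number of sound legs in the block. Finally, the quadratic part of the mean energy current is proportional to $\varphi^p\varphi^\theta=((\varphi^+)^2-(\varphi^-)^2)/2$. These facts give exactly the three types listed.

It remains to remove the mergings of type 2. They act on $F$ as $i\Omega\,\mathcal MF$, where $\mathcal M$ merges two legs into a heat leg with constant symbols. Apply (14) to $F-\mathcal MF$ instead of $F$. The frequency term of $\mathcal MF$ then cancels these mergings.

Since $\int dy\,(|\mathbf k'|^2+\mu)^{-1}\lesssim\omega(\mathbf k)^{-1}$, we have $\|\omega^{1/2}\mathcal MF\|\lesssim\|\omega F\|$. Any splitting or merging of a kernel $G$ contributes $\lesssim\|\omega^{1/2}G\|$, by $|t|\lesssim|\mathbf k|$ and Cauchy–Schwarz in $y$. Hence the other terms produced by $\mathcal MF$ are negligible. Its degree-two source vanishes because it has a heat leg. ∎

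We now use (13) to improve the estimate on $U$. Let $q$ be the largest modulus of a heat wave number in a configuration, with $q=0$ if there is no heat leg. Define

$$
P=|\mathbf k|^2+|\Omega|\,1_{|\Omega|\ge\mu},\qquad \Sigma=q^2(q+\mu)^{-1/2},
$$

$$
X_m^2=1+\sum_{l\le m}\|P^{1/2}U_l\|^2,\qquad Y_m^2=\sum_{l\le m}\|\Sigma^{1/2}U_l\|^2,\qquad Z_m=X_m+Y_m .
$$

Since $P+\Sigma\lesssim|\mathbf k|^2/\mu$, we know at the outset that $Z_m\lesssim\mu^{-1/2}$.

**Lemma 5.** *We have $Z_m\lesssim Z_{m+3}^{3/4}$ whenever $2m+8\le n$.*

*Proof.* For a kernel $F$ of degree $m$, put $a=\||\mathbf k|F\|$ and $b=\|(P+\mu+\Sigma)^{1/2}F\|$. We bound each part of $B(F)$ by Cauchy–Schwarz in $y$.

In type 1, $\Omega'$ changes with $y$ at speed $c$. Thus $\int_{|\Omega'|\ge\mu}dy/|\Omega'|\lesssim1$, and the set $|\Omega'|<\mu$ has measure $\lesssim\mu$. Splittings contribute $\lesssim aX_{m+1}+b$, and mergings contribute $\lesssim b$.

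For the other types we use

$$
\Big(\int|G|\,dy\Big)^2\lesssim\frac1{|\mathbf k|}\int|\mathbf k'|^2|G|^2dy,\qquad \Big(\int|G|\,dy\Big)^4\lesssim\int|G|^2dy\int y^2|G|^2dy .\tag{15}
$$

In type 2 we have $|t|^2/|\mathbf k|\lesssim P+\mu$, so the first inequality gives a contribution $\lesssim b$. Type 3 has two cases.

*Case I: $c|k_1|\le2P(\mathbf k)$.* Then $k_1^2/|\mathbf k|\lesssim P(\mathbf k)$. The first inequality bounds splittings by $b$ and mergings by $aX_{m-1}$.

*Case II: $c|k_1|>2P(\mathbf k)$.* Then $|\Omega'|+\mu\gtrsim|k_1|+\mu$. Also $k_1^2(|k_1|+\mu)^{-1/2}\le\Sigma(\mathbf k)$. The second inequality bounds mergings by $\sqrt{ab}\,Y_{m-1}$, and splittings with $|\Omega'|\ge\mu$ by $bX_{m+1}^{1/2}$. Splittings with $|\Omega'|<\mu$ have $|k_1|\lesssim\mu$, so the first inequality bounds them by $b$.

Altogether,

$$
|B(F)|\lesssim aX_{m+1}+bX_{m+1}^{1/2}+\sqrt{ab}\,Y_{m-1},\tag{16}
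$$

and the last term comes only from mergings in Case II.

First insert $F=\mathrm{sgn}(\Omega)1_{|\Omega|\ge\mu}U_l$, $l\le m$, into (13). This is the Hilbert-transform device from parabolic equations [15]. The source vanishes, since $++$ and $--$ have $\Omega=0$ in degree two. We have $a\lesssim1$ and $b\lesssim Z_m$, so

$$
X_m^2\lesssim Z_{m+1}^{3/2}.\tag{17}
$$

To estimate $Y_m$, choose a sufficiently large $C_1\lesssim1$. The region $\Sigma\le C_1P$ contributes $\lesssim X_m$. In the complementary region put $R=q+\mu$. There

$$
R\le C_1^{-2},\qquad |\mathbf k|\le R^{3/4},\qquad |\Omega|\le R .
$$

Fix a component of $U_l$, $l\le m$. By symmetry, restrict further to the set $\mathcal R$ on which the first leg is a heat leg with $|k_1|=q$. Let $\mathcal Y=\|1_{\mathcal R}\Sigma^{1/2}U_l\|$. Define a test kernel by replacing this leg with two $+$ legs $k_1/2\pm y$:

$$
F=\frac{k_1}{R}\,U_l(\mathbf k)\,1_{\mathcal R}\,1_{\sqrt R\le y\le2\sqrt R}.
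$$

On its support $|\mathbf k'|^2\asymp R$, and both $|\Omega'|$ and $\Sigma(\mathbf k')$ are $\lesssim R$. Hence $a,b\lesssim\mathcal Y$. The frequency term in (13) is $\lesssim\|\Omega'F/|\mathbf k'|\|\lesssim\mathcal Y$. The source vanishes because $F$ has degree at least three. The mergings of type 3 fall into three classes.

- Merging the two new legs gives a constant of modulus $\asymp1$ times $\int_{\mathcal R}k_1^2R^{-1/2}|U_l|^2=\mathcal Y^2$.
- Merging a new leg with an old one creates a heat leg with $|k_*|\asymp\sqrt R$. Since $R$ is small, the resulting frequency has modulus at least $c|k_*|/2\ge\mu$. This is Case I.
- Merging two old legs creates a heat leg with $|k_*|\lesssim R^{3/4}$, and the integration range is $\lesssim R^{3/4}$. Both configurations still have modulus $\asymp\sqrt R$. Cauchy–Schwarz bounds this term by $a\,\sup(R^{9/4}/R^2)^{1/2}\lesssim a$.

All other terms are covered by the first two terms of (16). Thus $\mathcal Y^2\lesssim\mathcal Y X_{m+2}$, and $Y_m\lesssim X_{m+2}$. Together with (17), this gives $Z_m\lesssim X_{m+2}\lesssim Z_{m+3}^{3/4}$. ∎

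Choose $i$ with $(3/4)^i\le\delta$, and take $n=6i+14$. Iterating Lemma 5 gives $Z_3\lesssim\mu^{-\delta/2}$. Finally, insert into (13) the degree-two kernel whose only component is

$$
F^{++}(k,-k)=1_{\sqrt\mu\le k\le2\sqrt\mu}.
$$

It has $\Omega=0$ and $a,b\lesssim\mu^{3/4}$. Its only merging has $k_1=0$ and so vanishes. The source is $\asymp\mu^{1/2}/Q$. By (16),

$$
\mu^{1/2}/Q\lesssim\mu^{3/4}X_3\lesssim\mu^{3/4-\delta/2}.
$$

Therefore $\kappa(\lambda)\gtrsim Q^2\gtrsim\mu^{-1/2+\delta}$. This completes the proof of (3). Letting $\lambda\to0$, then $T\to0$, and then $\delta\to0$ gives (4).

In summary, *the stretch and the momentum diffusivity have the full barrier as their activation energy, and the thermal conductivity has half of it*. The conductivity grows as $t^{1/2}$ up to the Kramers time $e^{\Delta/T}$ and then saturates, within the accuracy of (3). The ratio $D/\kappa$ therefore diverges as $e^{\Delta/2T}$. For the cosine potential with $V_0=1$, the exact exponents are $2$ for $\tau$ and $1$ for $\kappa$. The published fits for the noiseless chain are $1.72$ [3] and $1.2$ [1].

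The noise may be as weak as $e^{-o(1/T)}$, but the proof does not reach $\gamma=0$. We have bounded all limit points as $\lambda\to0$ without proving that they coincide. The polynomial prefactors and the Gaussian shape of the correlation functions predicted in [3,4] also remain to be established.

---

[1] S. Lepri, R. Livi and A. Politi, Phys. Rep. **377**, 1 (2003).

[2] C. Giardinà, R. Livi, A. Politi and M. Vassalli, Phys. Rev. Lett. **84**, 2144 (2000); O. V. Gendelman and A. V. Savin, Phys. Rev. Lett. **84**, 2381 (2000).

[3] S. G. Das and A. Dhar, arXiv:1411.5247.

[4] H. Spohn, arXiv:1411.3907.

[5] S. Olla, C. R. Physique **20**, 429 (2019).

[6] C. Bernardin and S. Olla, J. Stat. Phys. **145**, 1224 (2011).

[7] G. Basile, C. Bernardin and S. Olla, Commun. Math. Phys. **287**, 67 (2009).

[8] C. Bernardin and P. Gonçalves, Commun. Math. Phys. **325**, 291 (2014).

[9] C. Bernardin, P. Gonçalves, M. Jara, M. Sasada and M. Simon, arXiv:1409.6437.

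[10] C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau, Commun. Math. Phys. **244**, 455 (2004).

[11] J. Fritz, T. Funaki and J. L. Lebowitz, Probab. Theory Relat. Fields **99**, 211 (1994).

[12] S. Lifson and J. L. Jackson, J. Chem. Phys. **36**, 2410 (1962).

[13] H. Spohn, J. Stat. Phys. **154**, 1191 (2014).

[14] C. Landim and H.-T. Yau, Probab. Theory Relat. Fields **108**, 321 (1997).

[15] S. Kaplan, Ann. Scuola Norm. Sup. Pisa **20**, 395 (1966).
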